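\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{enumitem}

\theoremstyle{definition}
\newtheorem{conj}{Conjecture}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{rem}{Remark}
\newtheorem{thm}{Theorem}
\newtheorem{definition}{Definition}

\DeclareMathOperator{\UW}{UW}
\DeclareMathOperator{\Sc}{Sc}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Tor}{\mathbb{T}}

\title{Macroscopic Scalar Curvature and the Middle Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Riemannian $n$-manifolds whose unit balls have small volume and whose cycles of dimension at most $k$ can be filled locally. The cases $k=0$, $k=1$, and $k=n-2$ correspond to the forms of positive macroscopic scalar curvature considered by Guth, by Alpert, Balitskiy, and Guth, and by Isley. We find a sharp threshold at the middle dimension. If $\lfloor n/2\rfloor\le k\le n-3$, then the Urysohn $(n-k-1)$-width is bounded, independently of the topology. If $k<\lfloor n/2\rfloor$, then even the $(n-2)$-width can be arbitrarily large. We also prove the codimension two conjecture of Alpert, Balitskiy, and Guth for orientable, locally non-spin manifolds of dimension at least five. Finally, we show that for $\lfloor n/2\rfloor\le k\le n-2$, a $k$-connected universal cover of a closed $n$-manifold has macroscopic dimension either equal to $n$ or at most $n-k-1$.
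\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
The scalar curvature $\Sc_M$ of a Riemannian manifold $M^n$ measures how much volume its infinitesimal balls lack in comparison with Euclidean ones. Gromov predicted that a uniform deficit makes the manifold lose two dimensions at large scales.

Dimension at a given scale is measured by Urysohn width. The \emph{$q$-width} $\UW_q(M)$ is the infimum of the numbers $w$ for which $M$ has a continuous map to a $q$-dimensional simplicial complex with all fibers of diameter at most $w$. The least $q$ with $\UW_q(M)<\infty$ is the \emph{macroscopic dimension} $\dim_{mc}(M)$. Our Riemannian manifolds are connected and have no boundary, balls are open, and coefficients are integers unless we say otherwise.

\begin{conj}[Gromov, \cite{Gr}]\label{psc-conj}
If $M^n$ is complete and $\Sc_M\ge 1$, then $\UW_{n-2}(M)$ is bounded by a constant depending only on $n$.
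\end{conj}

This is known for $n\le 3$, and a recent preprint \cite{OAI} gives a proof for $n\ge4$. We are concerned with the macroscopic form of the problem, where scalar curvature is replaced by a \emph{volume condition} with parameters $r_0,v_0>0$:
\begin{itemize}
\item[(VC)] Every ball of radius $r_0$ has volume less than $v_0$.
\end{itemize}
By itself, this condition removes one dimension. Guth proved this for closed manifolds, and the complete case is contained in \cite[Theorem 1.5]{LLNR}; see also \cite{Pa}.

\begin{thm}[Guth 2017, \cite{Gu}]\label{guth-thm}
There is a constant $\kappa_n>0$ with the following property. If $M^n$ is complete and satisfies (VC) with $v_0=\kappa_nr_0^n$, then $\UW_{n-1}(M)<r_0$.
\end{thm}

The product of $\R^{n-1}$ with a short circle shows that (VC) cannot remove a second dimension. To exclude it, Alpert, Balitskiy, and Guth added a \emph{filling condition} with parameters $0<r_1<t_1$:
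\begin{itemize}
\item[(FC)] Every $1$-cycle in a ball of radius $r_1$ bounds in the concentric ball of radius $t_1$.
\end{itemize}

\begin{conj}[Alpert--Balitskiy--Guth 2024, \cite{ABG}]\label{abg-conj}
Given $n$, $r_1$, and $t_1$, there are $r_0$, $v_0$, and $C$ such that every closed $n$-manifold satisfying (VC) and (FC) has $\UW_{n-2}\le C$.
\end{conj}

For $n=3$ they obtained a bound which grows with the first Betti number. A companion conjecture from the same paper, phrased using universal covers of balls, was disproved for $n\ge4$ by Kumar and Sen \cite{KS}. Isley extended the three-dimensional bound to all dimensions by filling cycles of every dimension up to $n-2$. We quote the orientable case.

\begin{thm}[Isley 2026, \cite{Is}]\label{isley-thm}
Given $n$ and radii $0<r_j<t_j$, $1\le j\le n-2$, with $r_j>2t_{j-1}$, there are $r_0,v_0$ with the following property. Let $M^n$ be complete and orientable and satisfy (VC). Suppose that, for $1\le j\le n-2$, every $j$-cycle in a ball of radius $r_j$ bounds in the concentric ball of radius $t_j$. Then $\UW_1(M)\le 24(b_1(M)+1)t_{n-2}$.
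\end{thm}

These statements fit a common pattern. The product of $\R^{n-k-1}$ with a small sphere $S^{k+1}$ satisfies (VC), its cycles of dimension at most $k$ fill locally, and its macroscopic dimension is $n-k-1$. One is led to ask whether small volume and local filling up to dimension $k$ always bound the $(n-k-1)$-width. Theorem \ref{guth-thm}, Conjecture \ref{abg-conj}, and Theorem \ref{isley-thm} concern $k=0$, $k=1$, and $k=n-2$. To our knowledge, no general bound beyond Theorem \ref{guth-thm} was known for any $k\le n-3$.

\subsection{Main Result}
We answer this question for every $k\le n-3$. By a \emph{filling function} we mean a nondecreasing function $\rho:[1,\infty)\to[1,\infty)$ with $\rho(r)\ge r$. We say that $M$ satisfies (FC$_k$) \emph{with function $\rho$ up to radius $R$} if the following holds:
\begin{itemize}
\item[(FC$_k$)] For $1\le j\le k$ and $1\le r\le R$, every $j$-cycle in a ball of radius $r$ bounds in the concentric ball of radius $\rho(r)$.
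\end{itemize}

\begin{thm}[Main Theorem]\label{main-thm}
Let $n\ge4$ and $1\le k\le n-2$.
\begin{enumerate}[label=(\alph*)]
\item Suppose $k\ge\lfloor n/2\rfloor$, and let $q=\max\{2,n-k-1\}$. For every filling function $\rho$ there is a constant $R=R(n,\rho)$ with the following property. If a complete $n$-manifold $M$ satisfies (VC) with $r_0=1$, $v_0=\kappa_n$, and satisfies (FC$_k$) with function $\rho$ up to radius $R$, then
$$\UW_q(M)\le R.$$
The hypothesis (VC) may be weakened to $\UW_{n-1}(M)<1$.
\item Suppose $k<\lfloor n/2\rfloor$. For all $r_0,v_0>0$ and $R\ge 1$ there is a closed orientable $n$-manifold $M$ which satisfies (VC), satisfies (FC$_k$) with $\rho(r)=2r$ up to radius $R$, and has
$$\UW_{n-2}(M)\ge R.$$
Its universal cover satisfies (VC), satisfies (FC$_k$) at all radii, and has infinite $(n-2)$-width.
\end{enumerate}
\end{thm}

Thus filling cycles below the middle dimension gives no improvement at all on Theorem \ref{guth-thm}. When $k$ reaches $\lfloor n/2\rfloor$, about half of the dimensions disappear at once. For example, when $n=9$, filling up to dimension $3$ does not bound the $7$-width, while filling up to dimension $4$ bounds the $4$-width. The product $S^{k+1}\times\R^{n-k-1}$ shows that $n-k-1$ cannot be lowered.

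\begin{rem}
Part (a) involves no Betti numbers, and its volume condition does not depend on $\rho$. On the other hand, it uses fillings in each dimension at several radii, where Theorem \ref{isley-thm} uses one radius per dimension. For $k=n-2$ it bounds only the $2$-width, and we do not address whether $b_1$ is needed in Theorem \ref{isley-thm}.

For $k=1$, part (b) contradicts Conjecture \ref{abg-conj}. The obstruction is the mod $2$ Hopf invariant, which was already used in this way by Bolotov \cite{Bo2} and by Kumar and Sen \cite{KS}. The point of (b) is that this obstruction survives all the way to the threshold in (a).
\end{rem}

Two positive results hold below the threshold. First, the expected bound is always true in homology. We regard $M$ as a subset of $L^\infty(M)$ through the Kuratowski embedding.

\begin{thm}\label{hom-thm}
Let $1\le k\le n-2$ and let $\rho$ be a filling function. There is $R=R(n,\rho)$ with the following property. Suppose $M^n$ is complete, $\UW_{n-1}(M)<1$, and $M$ satisfies (FC$_k$) with function $\rho$ up to radius $R$. Then every cycle in $M$ of dimension at least $n-k$, with coefficients in any abelian group, bounds in the $R$-neighbourhood of $M$ in $L^\infty(M)$.
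\end{thm}

Second, Conjecture \ref{abg-conj} holds, with its original filling condition, for manifolds which are non-spin near every point. This is a quantitative counterpart of a theorem of Bolotov and Dranishnikov \cite{BD} on non-spin universal covers.

\begin{thm}\label{spin-thm}
Let $n\ge5$ and $0<r_1<t_1$, and put $r_0=r_1/2$ and $v_0=\kappa_nr_0^n$. Suppose $M^n$ is complete and orientable and satisfies (VC) and (FC). If no ball of radius $r_1$ in $M$ is spin, then
$$\UW_{n-2}(M)\le16t_1.$$
\end{thm}

Our last result concerns universal covers. Gromov \cite{Gr} conjectured that the universal cover of a closed $n$-manifold with torsion-free fundamental group never has macroscopic dimension $n-1$. Bolotov proved this for $n=3$ and found counterexamples in higher dimensions \cite{Bo1,Bo2}. We show that a much wider gap appears once the cover is connected up to the middle dimension.

\begin{thm}\label{top-thm}
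Let $\lfloor n/2\rfloor\le k\le n-2$, and let $M$ be a closed Riemannian $n$-manifold with $\pi_j(M)=0$ for $2\le j\le k$. Then
$$\dim_{mc}(\widetilde M)=n\qquad\text{or}\qquad\dim_{mc}(\widetilde M)\le n-k-1.$$
The second alternative holds if $\widetilde M$ satisfies (VC) with $v_0=\kappa_nr_0^n$ for some $r_0$. If it holds and $k=n-2$, then a finite cover of $M$ has the homotopy type of $S^n$ or of a connected sum of copies of $S^{n-1}\times S^1$.
\end{thm}

In particular, the filling hypothesis can be dropped from \cite[Theorem 4]{Is}, the macroscopic analogue of the classification of Chodosh, Li, and Liokumovich \cite{CLL}.

The proof of Theorem \ref{main-thm}(a) occupies the next two sections. In Section \ref{chain-sec} we use Poincar\'e duality to compress the chain complex of $M$ into dimension $n-k-1$. This works for every $k$ and gives Theorem \ref{hom-thm}. In Section \ref{map-sec} we use the fillings a second time, to transfer the compression from $M$ to its Rips complexes. This step needs $n-k-1\le k$, and it is the source of the threshold. Obstruction theory then turns chain maps into continuous maps. We construct the examples for part (b) in Section \ref{ex-sec}, and we prove Theorems \ref{spin-thm} and \ref{top-thm} in Sections \ref{spin-sec} and \ref{top-sec}.

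\section{Compressing Chains by Filling Cycles}\label{chain-sec}

\subsection{Controlled Chain Maps}
We begin with the standard passage from maps to covers. We include a proof because the maps in the definition of width need not be proper.

\begin{lem}\label{cover-lem}
If $M$ is complete and $\UW_q(M)<w$, then $M$ has a locally finite open cover of multiplicity at most $q+1$ by sets of diameter less than $w$.
\end{lem}

\begin{proof}
Let $f:M\to K$ be a map to a $q$-complex whose fibers have diameter less than $w$. Let $Y$ be the space of nonempty fibers, with the quotient topology. Suppose $E\subset M$ is closed, $C\subset M$ is compact, and $C'$ is the closed $w$-neighbourhood of $C$. Then
$$f^{-1}(f(E))\cap C=f^{-1}(f(E\cap C'))\cap C,$$
and this set is closed. Hence $M\to Y$ is a closed map with compact fibers, and so $Y$ is separable and metrizable. It is a countable union of compact sets which embed in $K$, so $\dim Y\le q$ by the countable sum theorem. Since $M\to Y$ is closed, $Y$ is covered by open sets whose preimages have diameter less than $w$. Take a locally finite open refinement of multiplicity at most $q+1$, and pull it back to $M$.
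\end{proof}

In this section and the next, $M$ is a complete $n$-manifold with $\UW_{n-1}(M)<1$. Let $\mathcal U$ be the cover given by Lemma \ref{cover-lem} for $q=n-1$ and $w=1$. Fix a triangulation $T$ of $M$ in which the closed star of each vertex lies in a member of $\mathcal U$ \cite[\S16]{Mu}. Its simplices have diameter less than $1$, and its vertex set $V$ meets each bounded set in finitely many points.

Let $\Delta$ be the simplicial complex whose simplices are all the finite nonempty subsets of $V$. We identify a simplex with its set of vertices. The simplices of diameter at most $r$ form the \emph{Rips complex} $\Delta_r$, and $T\subset\Delta_1$. For a finite set $A\subset V$, let $\Delta(A)$ be the subcomplex consisting of all subsets of $A$. For a finite set $A\subset M$, put
$$N_a(A)=\{v\in V:d(v,A)\le a\}.$$
We write $C_*$ for oriented simplicial chains and $L^{(j)}$ for the $j$-skeleton of a complex $L$.

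\begin{definition}
Let $L\subset\Delta$ be a subcomplex. A homomorphism $\varphi:C_*(L)\to C_*(\Delta)$, of any degree, has \emph{size at most $a$} if $\varphi(\sigma)$ is a chain in $\Delta(N_a(\sigma))$ for each simplex $\sigma$ of $L$. We call $L$ \emph{$(q,a)$-compressible} if there is an augmentation-preserving chain map $C_*(L)\to C_*(\Delta)$ of size at most $a$ which vanishes in all degrees greater than $q$.
\end{definition}

Sizes add under composition, and $\partial$ has size $0$. Compressibility is a fixed-scale relative of the coarse cohomological dimension of \cite{Mar}.

\begin{lem}\label{start-lem}
The complex $T$ is $(n-1,1)$-compressible.
\end{lem}

\begin{proof}
For each $v\in V$, choose $U(v)\in\mathcal U$ containing the closed star of $v$. For each set $U$ that is chosen, fix a vertex $p_U\in U$. The simplicial map $T\to\Delta$ given by $v\mapsto p_{U(v)}$ moves vertices by less than $1$. If $\sigma$ is an $n$-simplex, then the $n+1$ sets $U(v)$, $v\in\sigma$, have a common point, so two of them coincide. The induced chain map therefore vanishes in degree $n$.
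\end{proof}

\begin{lem}\label{homotopy-lem}
If $L$ is $(q,a)$-compressible, then there is a homomorphism $h:C_*(L)\to C_{*+1}(\Delta)$ of size at most $a$ such that
\begin{equation}\label{contraction}
\tau=\partial h\tau+h\partial\tau
\end{equation}
for every simplex $\tau$ of $L$ of dimension greater than $q$.
\end{lem}

\begin{proof}
Both the inclusion and the compressing map are carried by the acyclic carrier $\sigma\mapsto\Delta(N_a(\sigma))$. The acyclic carrier theorem \cite[\S13]{Mu} gives a chain homotopy between them with the same carrier.
\end{proof}

\subsection{Lowering the Dimension}
From now until the end of Section \ref{map-sec}, we also assume that $M$ satisfies (FC$_k$) with function $\rho$ up to radius $R$, where $1\le k\le n-2$. Put
$$\bar\rho(t)=\rho(t+1)+1.$$
Call a simplicial cochain on $T$ \emph{$t$-close} to $x\in V$ if each simplex in its support has a vertex in $N_t(x)$. The filling condition will be used only through the next lemma.

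\begin{lem}\label{fill-lem}
Let $x\in V$ and $t\ge0$. Assume that $R\ge\bar\rho(t)+1$, or that $M$ is orientable and $R\ge t+1$.
\begin{enumerate}[label=(\alph*)]
\item For $0\le j\le k$, every reduced $j$-cycle of $T$ with vertices in $N_t(x)$ bounds a chain of $T$ with vertices in $N_{\bar\rho(t)}(x)$.
\item For $n-k\le i\le n-1$, every $i$-cocycle which is $t$-close to $x$ is the coboundary of a cochain which is $\bar\rho(t)$-close to $x$.
\end{enumerate}
\end{lem}

\begin{proof}
The cycle in (a) lies in $B(x,t+1)$, so it bounds in $B(x,\rho(t+1))$. For $j=0$ this holds because balls are connected. It then bounds simplicially in the subcomplex generated by the simplices meeting $B(x,\rho(t+1))$. The vertices of that subcomplex lie in $N_{\bar\rho(t)}(x)$.

For (b), let $O_t$ be the union of the open stars of the vertices in $N_t(x)$. The cochains which are $t$-close to $x$ are those vanishing on the subcomplex $M\setminus O_t$, so they compute $H_c^*(O_t)$. We have
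$$O_t\subset B(x,t+1)\subset B(x,\rho(t+1))\subset O_{\bar\rho(t)}\subset B(x,\bar\rho(t)+1).$$
The last ball is orientable, either because $M$ is or because all its loops are null-homologous in $M$. Poincar\'e duality identifies the map $H^i_c(O_t)\to H^i_c(O_{\bar\rho(t)})$ with the map $H_{n-i}(O_t)\to H_{n-i}(O_{\bar\rho(t)})$ induced by inclusion. This map is zero, since $1\le n-i\le k$.
\end{proof}

\begin{prop}\label{chain-prop}
Define $a_0=1$ and $a_{j+1}=\bar\rho(a_j)+2a_j+1$. If $R$ is large enough for Lemma \ref{fill-lem} to apply with $t=a_{k-1}$, then $T$ is $(n-k-1,a_k)$-compressible.
\end{prop}

\begin{proof}
We show by induction on $j\le k$ that $T$ is $(n-j-1,a_j)$-compressible. The case $j=0$ is Lemma \ref{start-lem}. Let $j<k$, put $i=n-j-1$ and $a=a_j$, and suppose $\varphi$ is an augmentation-preserving chain map of size at most $a$ which vanishes above degree $i$.

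Choose an orientation and a vertex $x_s$ for each $i$-simplex $s$ of $\Delta$. For an $i$-simplex $\sigma$ of $T$, write
$$\varphi(\sigma)=\sum_s c_s(\sigma)\,s.$$
Each $c_s$ is a cocycle on $T$, because $\varphi\partial=\partial\varphi=0$ on $C_{i+1}(T)$. If $c_s(\sigma)\ne0$, then $s\subset N_a(\sigma)$. Hence $c_s$ is $a$-close to $x_s$, and $c_s=0$ unless $s$ has diameter at most $2a+1$.

Since $n-k\le i\le n-1$, Lemma \ref{fill-lem}(b) gives cochains $b_s$ which are $\bar\rho(a)$-close to $x_s$ and satisfy $b_s\circ\partial=c_s$. We take $b_s=0$ when $c_s=0$. For an $(i-1)$-simplex $\tau$ of $T$, define
$$D(\tau)=\sum_sb_s(\tau)\,s,$$
and let $D$ be zero in the other degrees. If $b_s(\tau)\neq0$, then $s\subset N_{a_{j+1}}(\tau)$. So the sum is finite, and $D$ has size at most $a_{j+1}$.

The chain map $\varphi'=\varphi-\partial D-D\partial$ preserves augmentation and has size at most $a_{j+1}$. It vanishes above degree $i$. It also vanishes in degree $i$, since there $D\partial=\varphi$.
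\end{proof}

\begin{proof}[Proof of Theorem \ref{hom-thm}]
It suffices to treat a simplicial cycle $z$ of $T$. By Proposition \ref{chain-prop} and Lemma \ref{homotopy-lem}, we have $z=\partial hz$, where $hz$ is a chain in $\Delta_{2a_k+1}$. Extend the inclusion $V\subset L^\infty(M)$ affinely over this complex. The image lies within distance $2a_k+1$ of $M$. On $T$, the resulting map is joined to the Kuratowski embedding by a straight-line homotopy which stays within distance $1$ of $M$. So $R=2a_k+2$ suffices.
\end{proof}

\section{Bounding Width Above the Threshold}\label{map-sec}

A compression of $T$ removes only the first obstruction to deforming $M$ into $\Delta^{(q)}$. To remove the others, we show that they are pulled back from Rips complexes which can be compressed as well.

\subsection{Compressing Rips Complexes}
For $r\ge1$, define $\beta_0(r)=0$ and $\beta_j(r)=\bar\rho(\beta_{j-1}(r)+r)$.

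\begin{prop}\label{rips-prop}
Suppose $T$ is $(q,a)$-compressible and $q\le k$. If $R\ge\beta_{q+1}(r)+1$, then $\Delta_r$ is $(q,a+\beta_{q+1}(r))$-compressible.
\end{prop}

\begin{proof}
We construct a chain map $\psi:C_*(\Delta_r^{(q+1)})\to C_*(T)$ of size at most $\beta_j(r)$ in degree $j$. Let $\psi(v)=v$ on vertices. Suppose $\psi$ is defined below degree $j$, where $1\le j\le q+1$. Let $\sigma$ be a $j$-simplex of $\Delta_r$, and let $x$ be one of its vertices. Then $\psi(\partial\sigma)$ is a reduced $(j-1)$-cycle with vertices in $N_{\beta_{j-1}(r)+r}(x)$. Since $j-1\le q\le k$, Lemma \ref{fill-lem}(a) fills it by a chain with vertices in $N_{\beta_j(r)}(x)$. Take this chain to be $\psi(\sigma)$.

Let $\varphi$ be the compressing map of $T$. Define $\theta:C_*(\Delta_r)\to C_*(\Delta)$ to be $\varphi\psi$ in degrees at most $q$, and zero in all higher degrees. For a $(q+1)$-simplex $\tau$ we have
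$$\theta\partial\tau=\varphi\psi\partial\tau=\partial\varphi\psi\tau=0,$$
because $\varphi$ vanishes in degree $q+1$. So $\theta$ is a chain map. It preserves augmentation and has the stated size.
\end{proof}

\subsection{From Chains to Maps}
We now carry out, with quantitative control, the obstruction argument behind Alexandroff's theorem that covering dimension and cohomological dimension agree for finite-dimensional compacta \cite{Al}. See \cite{Dr} for an asymptotic version of that theorem.

We say that a continuous map $g$ from a subcomplex of $\Delta$ to $\Delta^{(q)}$ has \emph{size at most $c$} if it sends each simplex $\sigma$ into $\Delta(N_c(\sigma))^{(q)}$.

\begin{lem}[Extension Lemma]\label{ext-lem}
Let $j\ge q\ge2$, and let $L\subset\Delta_r$ be $(q,a)$-compressible. If there is a map $g:\Delta_{r+2a}^{(j)}\to\Delta^{(q)}$ of size at most $c$, then there is a map $L^{(j+1)}\to\Delta^{(q)}$ of size at most $c+a$.
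\end{lem}

\begin{proof}
For each simplex $\sigma$ of $L$, put
$$K_\sigma=\Delta(N_a(\sigma)),\qquad Y_\sigma=\Delta(N_{a+c}(\sigma))^{(q)}.$$
Since $q\ge2$, the space $Y_\sigma$ is simply connected, and we may ignore base points in $\pi_j(Y_\sigma)$. The complex $K_\sigma$ lies in $\Delta_{r+2a}$, and $g$ maps its $j$-skeleton into $Y_\sigma$. Let
$$o_\sigma:C_{j+1}(K_\sigma)\to\pi_j(Y_\sigma)$$
be the obstruction cocycle, which assigns to a $(j+1)$-simplex the class of $g$ on its boundary. It satisfies $o_\sigma\circ\partial=0$. If $\sigma$ is a face of $\tau$, then $K_\sigma\subset K_\tau$ and $Y_\sigma\subset Y_\tau$, and the cocycles $o_\sigma$ and $o_\tau$ are compatible with these inclusions.

Let $h$ be given by Lemma \ref{homotopy-lem}. For a $j$-simplex $\sigma$ of $L$, the chain $h\sigma$ lies in $K_\sigma$, so we can define
$$e(\sigma)=o_\sigma(h\sigma)\in\pi_j(Y_\sigma).$$
If $\tau$ is a $(j+1)$-simplex of $L$, then every term of (\ref{contraction}), and the chain $h\tau$ itself, lies in $K_\tau$. Applying $o_\tau$ gives
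\begin{equation}\label{coboundary}
o_\tau(\tau)=o_\tau(h\partial\tau)=\sum_\sigma[\tau:\sigma]\,e(\sigma)\quad\text{in }\pi_j(Y_\tau),
\end{equation}
where $\sigma$ runs over the $j$-faces of $\tau$ and $[\tau:\sigma]$ is the incidence number.

Define $g'$ on $L^{(j)}$ by keeping $g$ on $L^{(j-1)}$ and, in the interior of each $j$-simplex $\sigma$, adding to $g$ a sphere in $Y_\sigma$ which represents $-e(\sigma)$. Then $g'(\sigma)\subset Y_\sigma$. The class of $g'|_{\partial\tau}$ in $\pi_j(Y_\tau)$ is $o_\tau(\tau)-\sum_\sigma[\tau:\sigma]e(\sigma)$, which is zero by (\ref{coboundary}). So $g'$ extends over each $\tau$ with values in $Y_\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-thm}(a)]
By Theorem \ref{guth-thm} we may assume $\UW_{n-1}(M)<1$. Since $k\ge\lfloor n/2\rfloor\ge2$, we have $2\le q\le k$. Put $\alpha(r)=a_k+\beta_{q+1}(r)$, and define radii $s_n<s_{n-1}<\dots<s_q$ by
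$$s_n=1,\qquad s_j=s_{j+1}+2\alpha(s_{j+1}).$$
They depend only on $n$, $k$, and $\rho$. Let $R\ge s_q+1$. Propositions \ref{chain-prop} and \ref{rips-prop} then show that $\Delta_{s_j}$ is $(q,\alpha(s_j))$-compressible for $q<j\le n$.

The inclusion $\Delta_{s_q}^{(q)}\to\Delta^{(q)}$ has size $0$. Apply Lemma \ref{ext-lem} with $L=\Delta_{s_{j+1}}$ for $j=q,\dots,n-1$ in turn. We obtain a map $\Delta_1^{(n)}\to\Delta^{(q)}$ of size at most
$$c=\alpha(s_{q+1})+\dots+\alpha(s_n)=\frac{s_q-1}{2}.$$
Let $g:M\to\Delta^{(q)}$ be its restriction to $T$. For $x\in M$, every vertex of the smallest simplex containing $g(x)$ is within distance $c+1$ of $x$. Each fiber of $g$ therefore has diameter at most $2c+2=s_q+1\le R$. Taking the largest value over $k$ makes $R$ depend only on $n$ and $\rho$.
\end{proof}

\section{Constructing Wide Manifolds Below the Threshold}\label{ex-sec}

In this section we prove Theorem \ref{main-thm}(b). Fix $1\le k<\lfloor n/2\rfloor$, and put $m=n-1$ and $\Tor^m=\R^m/\Z^m$.

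\subsection{The Manifold}
Let $f$ be a proper smooth map from a stably framed $n$-manifold to $\R^m$ or to a flat $m$-torus. The fiber over a regular value $y$ is a closed $1$-manifold with a framed normal bundle, so it inherits a stable framing. Write $\omega(f,y)$ for its class in the framed bordism group $\Omega_1^{fr}\cong\Z_2$.

\begin{lem}\label{surgery-lem}
There are a closed connected stably framed $n$-manifold $X$ and a homotopy class of maps $X\to\Tor^m$ such that every smooth map $f$ in this class has the following properties:
\begin{enumerate}[label=(\alph*)]
\item $f$ induces an isomorphism on $\pi_1$, and $\pi_j(X)=0$ for $2\le j\le k$;
\item $\omega(f,y)\ne0$ for every regular value $y$.
\end{enumerate}
\end{lem}

\begin{proof}
Give $\Tor^m\times S^1$ its translation-invariant framing. Every fiber of the projection to $\Tor^m$ is a circle with the Lie framing, which generates $\Omega^{fr}_1$. By surgery below the middle dimension \cite[Theorem 1.2]{Wa}, any map from a closed stably framed $n$-manifold to a finite complex is framed bordant to an $\lfloor n/2\rfloor$-connected map. Apply this to the projection. Since $k+1\le\lfloor n/2\rfloor$, the resulting map $X\to\Tor^m$ satisfies (a).

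Any smooth $f$ in its homotopy class is also framed bordant to the projection. The preimage of a generic point $y$ in such a bordism is a framed bordism from the Lie circle to $f^{-1}(y)$. This gives (b), because $\omega(f,\cdot)$ is locally constant on the open set of regular values.
\end{proof}

\subsection{The Metric}
Choose nonzero vectors $v_1,\dots,v_p\in\Z^m$ such that the convex hull of the unit vectors $v_i/|v_i|$ contains the closed ball of radius $1/1.1$ about the origin. Every $w\in\R^m$ can then be written as
\begin{equation}\label{directions}
w=\sum_i\mu_iv_i,\qquad\mu_i\ge0,\qquad\sum_i\mu_i|v_i|\le1.1\,|w|.
\end{equation}
Represent the classes $v_i\in\pi_1(X)$ by disjoint embedded loops $\gamma_i$. Choose $f$ in Lemma \ref{surgery-lem} so that each $f\circ\gamma_i$ is a closed geodesic, necessarily of length $|v_i|$.

We collapse $X$ by a construction familiar from systolic geometry \cite{Ba}. Fix any metric $g_X$ on $X$ and let
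$$g_\varepsilon=f^*g_{\mathrm{flat}}+\varepsilon^2g_X.$$
Since $df$ has rank less than $n$, the volume of $(X,g_\varepsilon)$ tends to zero with $\varepsilon$. We take $\varepsilon\le1$ small enough that each $\gamma_i$ has length at most $1.1|v_i|$. Let $d_\varepsilon$ be the induced distance on the universal cover $\widetilde X$, and let $F:\widetilde X\to\R^m$ be a lift of $f$. This map is proper and $\Z^m$-equivariant.

\begin{lem}\label{metric-lem}
There is a constant $C>0$, independent of $\varepsilon$, with the following properties:
\begin{enumerate}[label=(\alph*)]
\item $|F(x)-F(x')|\le d_\varepsilon(x,x')\le1.21\,|F(x)-F(x')|+C$ for all $x,x'\in\widetilde X$;
\item for all $y\in\R^m$ and $r>0$, every map from a finite complex of dimension at most $k$ into $F^{-1}(B(y,r))$ is null-homotopic in $F^{-1}(B(y,r+C))$.
\end{enumerate}
\end{lem}

\begin{proof}
The lower bound in (a) is immediate. Let $D$ be the $d_1$-diameter of a compact fundamental domain, and note that $d_\varepsilon\le d_1$. Every point is within distance $D$ of a lift of $\gamma_i$. Writing the deck action additively, we get $d_\varepsilon(x,x+\ell v_i)\le1.1\,\ell|v_i|+2D$ for all integers $\ell\ge0$. Apply (\ref{directions}) to $w=F(x')-F(x)$, and put $u=\sum_i\lfloor\mu_i\rfloor v_i$. Then
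$$d_\varepsilon(x,x+u)\le1.21\,|w|+2pD,\qquad|F(x+u)-F(x')|\le\sum_i|v_i|.$$
As $F$ is proper and equivariant and $X$ is compact, the second inequality bounds $d_1(x+u,x')$ by a constant. This proves (a).

For (b), triangulate $X$ and $\Tor^m$, lift the triangulations, and let $F_1$ be a lift of a cellular approximation of $f$. Since $\widetilde X$ is $k$-connected, we can construct an equivariant map $s$ from the $(k+1)$-skeleton of $\R^m$ to $\widetilde X$, one orbit of cells at a time. In the same way we construct an equivariant homotopy from the inclusion of $\widetilde X^{(k)}$ to $s\circ F_1$. By equivariance, $F_1-F$ and $F\circ s-\mathrm{id}$ are bounded, and $F$ varies by a bounded amount along each track of the homotopy.

Given a map $\zeta$ as in (b), first deform it into $\widetilde X^{(k)}$, keeping each point within a closed simplex. Then deform it to $s\circ F_1\circ\zeta$. The map $F_1\circ\zeta$ takes values in a ball $B(y,r+C_1)$ and contracts there. By cellular approximation, it contracts in the part of the $(k+1)$-skeleton lying in $B(y,r+C_2)$. Apply $s$ to this contraction. None of the constants depends on $\zeta$, $y$, $r$, or $\varepsilon$.
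\end{proof}

\begin{proof}[Proof of Theorem \ref{main-thm}(b)]
Put $\lambda=1/(3C)$, $M_\infty=(\widetilde X,\lambda^2g_\varepsilon)$, and $\Phi=\lambda F$. Then $\Phi:M_\infty\to\R^m$ is $1$-Lipschitz. For $r\ge1$, Lemma \ref{metric-lem}(a) gives
$$B(x,r)\subset\Phi^{-1}\big(B(\Phi(x),r)\big)\subset\Phi^{-1}\big(B(\Phi(x),r+\lambda C)\big)\subset B(x,2r),$$
because $1.21r+2.21\lambda C<2r$. By Lemma \ref{metric-lem}(b), any map from a finite complex of dimension at most $k$ into $B(x,r)$ is null-homotopic in $B(x,2r)$. Every singular $j$-cycle is the image of a cycle in a finite $j$-complex, so (FC$_k$) holds at all radii. A ball of radius $r_0$ meets a number of fundamental domains which is bounded independently of $\varepsilon$. Hence (VC) holds when $\varepsilon$ is small.

For an integer $\ell$ with $\lambda\ell>4\max\{R,r_0\}$, let $M_\ell=M_\infty/\ell\Z^m$. This manifold is closed and stably framed, hence orientable. Nontrivial deck transformations move every point by at least $\lambda\ell$. So balls of radius at most $2\max\{R,r_0\}$ project homeomorphically onto balls, and $M_\ell$ satisfies (VC), and (FC$_k$) up to radius $R$. The map $\Phi$ descends to a $1$-Lipschitz map $\Phi:M_\ell\to\R^m/\lambda\ell\Z^m$. For finite or infinite $\ell$, each regular fiber of $\Phi$ is isomorphic, as a framed manifold, to a regular fiber of $f$. Thus $\omega(\Phi,y)\ne0$ for all regular values $y$.

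We claim that $\UW_{n-2}(M_\ell)\ge\lambda\ell/4$, including the case $\ell=\infty$. If not, Lemma \ref{cover-lem} gives a locally finite open cover $\{U\}$ of multiplicity at most $m$, by sets of diameter less than some finite $w\le\lambda\ell/4$. Choose points $x_U\in U$ and a smooth partition of unity $\chi_U$ subordinate to the cover. For $x\in U$, let $e_U(x)$ be the shortest vector from $\Phi(x)$ to $\Phi(x_U)$. It has length less than $w$ and depends smoothly on $x$. Define
$$\Phi_t(x)=\Phi(x)+t\sum_U\chi_U(x)e_U(x),\qquad0\le t\le1.$$
This homotopy is proper, since it moves $\Phi$ by at most $w$. The image of $\Phi_1$ lies in countably many affine simplices of dimension at most $m-1$, so it has measure zero. By Sard's theorem there is a point $y$ outside this image which is a regular value of both $\Phi$ and the homotopy. Its preimage in $M_\ell\times[0,1]$ is a compact framed surface with boundary $\Phi^{-1}(y)$. Then $\omega(\Phi,y)=0$, a contradiction.
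\end{proof}

\section{Cancelling the Obstruction in Non-Spin Manifolds}\label{spin-sec}

The examples of the previous section are spin. We now show that for $k=1$, a nearby surface on which $w_2$ is nonzero can be used to cancel the Hopf obstruction. Bolotov and Dranishnikov \cite{BD} exploit the same phenomenon through surgery. We modify the map directly, which keeps track of distances.

\begin{proof}[Proof of Theorem \ref{spin-thm}]
Rescale so that $r_1=2$, and write $t=t_1>2$ and $q=n-2\ge3$. Then $\UW_{n-1}(M)<1$, and we use the notation of Section \ref{chain-sec}. For $x\in M$ and $c\ge 1$, put
$$Y(x,c)=\Delta(N_c(x))^{(q)}.$$
This space is homotopy equivalent to a finite wedge of $q$-spheres. Since $q\ge3$, it is $2$-connected. Moreover, every element of $\pi_{q+1}(Y(x,c))$ has order at most two and has the form $u\circ\eta$, where $u\in\pi_q(Y(x,c))$ and $\eta$ generates $\pi_{q+1}(S^q)$.

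The manifold $M$ is orientable and satisfies (FC$_1$) with $\rho(r)=\max\{r,t\}$ up to radius $2$. By Proposition \ref{chain-prop}, $T$ is $(q,t+4)$-compressible. Apply Lemma \ref{ext-lem} with $L=T$ and $j=q$, starting from the inclusion. This gives a map $g:T^{(n-1)}\to\Delta^{(q)}$ of size at most $t+4$. Extend it radially over each $n$-simplex $\tau$ minus its barycenter $p_\tau$. Then $g(x)\in Y(x,4t)$ wherever $g$ is defined. On a small sphere around $p_\tau$, the map $g$ represents $u_\tau\circ\eta$ for some $u_\tau\in\pi_q(Y(p_\tau,5t))$. We will create a second singular point with the same class, and then cancel the two.

Since $B(p_\tau,2)$ is not spin, it contains a mod $2$ cycle of dimension two on which $w_2(M)$ is nonzero. Lift this cycle to an integral chain $z$. Then $\partial z=2y$ for a $1$-cycle $y$, and by (FC) we have $y=\partial y'$ in $B(p_\tau,t)$. The integral cycle $z-2y'$ also pairs nontrivially with $w_2(M)$. Represent it by an oriented surface and pass to a suitable component. We obtain a closed connected oriented surface $\Sigma_\tau$ in $B(p_\tau,t)$ on which $w_2(M)$ is nonzero.

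These surfaces form a locally finite family. Since $n\ge5$, general position makes them embedded, pairwise disjoint, and disjoint from all barycenters. Choose disjoint closed tubular neighbourhoods $E'_\tau\subset B(p_\tau,t)$ which avoid the barycenters, and thinner ones $E_\tau\subset E'_\tau$. The map $g$ sends $E'_\tau$ into the $2$-connected space $Y(p_\tau,5t)$, so $g|_{E_\tau}$ is null-homotopic there. By homotopy extension, we may change $g$ in the interior of $E'_\tau$, with values in the same space, so that it is constant on $E_\tau$.

The normal bundle of $\Sigma_\tau$ is oriented, has rank $q$, and has nonzero $w_2$. It is trivial over the complement of an open disk $D\subset\Sigma_\tau$, and its clutching function along $\partial D$ generates $\pi_1(SO(q))$. The trivialization gives a map
$$E_\tau|_{\Sigma_\tau\setminus D}\to D^q/\partial D^q=S^q,$$
which we extend by the base point over the rest of $\partial E_\tau$. On the boundary of the $n$-ball $E_\tau|_{\overline D}$, this map represents the image of the clutching function under the $J$-homomorphism, namely $\eta$. Extend it radially over this ball minus its center $p'_\tau$. Compose with a representative of $u_\tau$ based at the constant value of $g$ on $E_\tau$, and take the result as the new definition of $g$ on $E_\tau\setminus\{p'_\tau\}$.

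Now $g$ is defined away from the points $p_\tau$ and $p'_\tau$, and it satisfies $g(x)\in Y(x,6t)$. It represents $u_\tau\circ\eta$ around both $p_\tau$ and $p'_\tau$. Join these two points by an embedded arc in $B(p_\tau,t)$, choosing the arcs pairwise disjoint. Thicken the arcs to disjoint closed $n$-balls $Q_\tau\subset B(p_\tau,t)$. The map $g$ sends $Q_\tau\setminus\{p_\tau,p'_\tau\}$ into $Y(p_\tau,7t)$, and its class on $\partial Q_\tau$ is $2(u_\tau\circ\eta)=0$. So we can redefine $g$ on the whole interior of $Q_\tau$, with values in $Y(p_\tau,7t)$.

The result is a continuous map $g:M\to\Delta^{(n-2)}$ with $g(x)\in Y(x,8t)$ for all $x$. Its fibers have diameter at most $16t$.
\end{proof}

\section{Macroscopic Dimension and Topology}\label{top-sec}

It remains to prove Theorem \ref{top-thm}. The Extension Lemma does not apply to graphs, so the case $k=n-2$ needs a separate argument, in the spirit of \cite{ABG,CLL,Is}.

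\begin{lem}\label{tree-lem}
In the notation of Section \ref{chain-sec}, suppose $T$ is $(1,a)$-compressible and $H_1(M)=0$. Then $\dim_{mc}(M)\le1$.
\end{lem}

\begin{proof}
Let $z$ be the midpoint of a minimizing geodesic from $x$ to $y$, and let $\gamma$ be any path from $x$ to $y$. We claim that $\gamma$ passes within $3a+5$ of $z$. We may assume that $D=d(x,z)$ exceeds $a+1$.

Approximate the geodesic and $\gamma$ by edge paths $P$ and $P'$ with common endpoints $x',y'$, so that $d(x,x')\le 1$, $d(y,y')\le1$, and all vertices are within distance $1$ of the respective original paths. Let $\varphi$ be the compressing map. Since $P-P'$ is a boundary and $\varphi$ vanishes in degree $2$, we have $\varphi P=\varphi P'$.

The $0$-chains $\varphi x'$ and $\varphi y'$ have augmentation $1$. The first is supported where $d(x,\cdot)\le D$, and the second where $d(x,\cdot)>D$. As $\partial\varphi P=\varphi y'-\varphi x'$, the chain $\varphi P$ contains an edge $\{v,v'\}$ with $d(x,v)\le D<d(x,v')$. Both $v$ and $v'$ are within $a+2$ of a single point $z'$ of the geodesic. Hence $d(z,z')=|d(x,z')-D|\le a+2$, and $d(v,z)\le2a+4$. The same edge occurs in $\varphi P'$, so $v$ is within $a+1$ of $\gamma$. This proves the claim.

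The claim is Manning's bottleneck property, and a geodesic space with this property is quasi-isometric to a simplicial tree \cite[Theorem 4.6]{Man}. Restrict a quasi-isometry to $V$, and extend it skeleton by skeleton, sending each simplex into the subtree spanned by the images of its vertices. This gives a continuous map to a tree with uniformly bounded fibers.
\end{proof}

\begin{proof}[Proof of Theorem \ref{top-thm}]
Suppose $\dim_{mc}(\widetilde M)<n$. By Theorem \ref{guth-thm}, this is the case under the stated volume condition. Rescale so that $\UW_{n-1}(\widetilde M)<1$.

The cover $\widetilde M$ is $k$-connected. Each ball lies in a finite subcomplex, whose homology in degrees $1,\dots,k$ is finitely generated and therefore dies in a larger ball. The deck group acts cocompactly, so the larger radius can be chosen independently of the center. Thus $\widetilde M$ satisfies (FC$_k$) at all radii, for some filling function. If $k\le n-3$, then Theorem \ref{main-thm}(a) gives $\dim_{mc}(\widetilde M)\le n-k-1$. If $k=n-2$, the same bound follows from Proposition \ref{chain-prop} and Lemma \ref{tree-lem}.

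In the latter case $\pi_1(M)$ is virtually free, since this holds whenever $\dim_{mc}(\widetilde M)\le1$ \cite[Theorem 6]{Is}. Pass to an orientable finite cover with free fundamental group. By \cite[Sections 2 and 3]{GS}, a closed orientable $n$-manifold with free fundamental group and $\pi_2=\dots=\pi_{n-2}=0$ has the homotopy type of $S^n$ or of a connected sum of copies of $S^{n-1}\times S^1$.
\end{proof}

\begin{rem}
Theorem \ref{top-thm} is sharp in two ways. The manifold $S^{k+1}\times\Tor^{n-k-1}$ attains the value $n-k-1$. For $k<\lfloor n/2\rfloor$, the manifold $X$ of Section \ref{ex-sec} has a $k$-connected universal cover of macroscopic dimension exactly $n-1$.

Theorems \ref{main-thm}(a) and \ref{top-thm} use (VC) only to bound the $(n-1)$-width. Granting the main result of the preprint \cite{OAI}, they therefore remain true when (VC) is replaced by a sufficiently large lower bound on scalar curvature, depending only on $n$.
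\end{rem}

\end{document}
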